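# Canonical desingularization in characteristic zero, functorial for flat morphisms with complete intersection fibres

Claude

*Autonomous unpublished manuscript*

## Contents

Chapter I. Introduction

1. A desingularization to which flat morphisms lift
2. Examples
3. Basic notions

Chapter II. Finiteness of flat charts

4. A bound for the degree
5. Rigidity
6. Finitely many charts suffice

Chapter III. Desingularization

7. Making a centre admissible
8. Proof of the main theorem

## Chapter I. Introduction

We construct a resolution of singularities to which ramified flat morphisms lift. Throughout, $k$ is a field of characteristic zero, a *variety* is a separated scheme of finite type over $k$ (possibly non-reduced), and a *manifold* is a smooth variety.

Bierstone and Milman proved that Hironaka's desingularization [H] can be carried out in such a way that every local isomorphism lifts ([BM1, Theorems 1.6, 1.10, 13.2]; see also [V]). This has since been extended to smooth morphisms [W1], [Ko], [BM2], to regular morphisms [BMT], [T2], [T3], and, using stacks and a fixed logarithmic structure, to logarithmically smooth morphisms [ATW1]. The weighted algorithm [ATW2] and its recent variants [AT], [W2] are again functorial for smooth morphisms. No resolution is functorial for all morphisms [Ko, Example 3.4]. We treat the following class.

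(0.1) A morphism of varieties is *weakly syntomic* if it is flat and every fibre is a local complete intersection at each of its associated points.

(0.2) This class contains:

(1) every flat morphism of manifolds $g\colon N\to M$, and its restriction $g^{-1}(X)\to X$ over any subvariety $X$ of $M$;

(2) every *syntomic* morphism (flat, with local complete intersection fibres), and hence every flat morphism whose source is a local complete intersection [Av];

(3) every flat morphism with reduced fibres.

The difficulty lies in non-reduced fibres, and is already present for finite morphisms. A finite flat morphism $Y\to X$ changes the singularities and their invariants. The resolution of $Y$ has to be chosen once, and must dominate the resolution of every $X$ over which $Y$ is locally spread in this way. We show that this imposes only finitely many conditions on $Y$.

For morphisms of the ambient manifolds, we thus need no hypothesis besides flatness, and flatness cannot be omitted (Example 2.2). We do not settle the case of an arbitrary flat morphism of singular varieties; see Remarks 1.4.

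## 1. A desingularization to which flat morphisms lift

Following [CJS] and [T3], we record exceptional divisors on the singular variety itself. A *boundary* $E$ on a reduced variety $X$ is a finite ordered list of locally principal closed subschemes.

A closed subscheme $C$ is *transverse* to $E$ if $C$ is smooth and the following holds at each $z\in C$: the equations of the members of $E$ that pass through $z$, but do not contain $C$ near $z$, have linearly independent differentials on $C$. We call $C$ *admissible* if, in addition, $X$ is normally flat along $C$.

Let $\sigma$ be a blowing-up with exceptional ideal $\mathcal I_{\rm exc}$. The transform of $E$ consists of the subschemes defined by $(\sigma^*\mathcal I_H:\mathcal I_{\rm exc})$, $H\in E$, followed by the exceptional divisor. For an admissible centre, this divides the equation of $H$ by that of the exceptional divisor where the centre lies in $H$, and simply pulls it back elsewhere.

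A *pair* $(X,\mathcal I)$ is a reduced variety together with an ideal sheaf whose zero set is nowhere dense. Put $B(X,\mathcal I)=\operatorname{Sing}X\cup V(\mathcal I)$.

**Theorem 1.1.** *To every pair $(X,\mathcal I)$ one can associate a finite sequence of blowings-up*
$$X'=X_r\longrightarrow\cdots\longrightarrow X_1\longrightarrow X_0=X,$$
*with boundaries $E_0=\emptyset,E_1,\dots,E_r=E'$, such that:*

*(1) Each centre is admissible and lies over $B(X,\mathcal I)$.*

*(2) $X'$ is smooth, $E'$ has simple normal crossings, and $\mathcal I\mathcal O_{X'}$ is the ideal of a divisor supported in $E'$.*

*(3) The sequence commutes with smooth morphisms of constant relative dimension, up to blowings-up with empty centre.*

*(4) Let $f\colon Y\to X$ be weakly syntomic, with $Y$ reduced, and let $Y'$ be associated to $(Y,\mathcal I\mathcal O_Y)$. Then $f$ lifts to a unique morphism $Y'\to X'$.*

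By uniqueness, the lifts are compatible with composition. If $X$ is embedded in a manifold, we can blow up the same centres in the manifold. Its exceptional divisors then restrict to the $E_j$, and transversality becomes the usual normal crossings condition. Taking first $\mathcal I=\mathcal O_X$, and then $X$ smooth, we obtain the following counterparts of [BM1, Theorems 1.6 and 1.10].

**Corollary 1.2.** *A reduced closed subvariety $X$ of a manifold $M$ has a canonical embedded desingularization $X'\subset M'$. The centres are smooth, lie in the strict transforms of $X$ and over $\operatorname{Sing}X$, and have normal crossings with the exceptional divisors. The strict transforms are normally flat along the centres. If $g\colon N\to M$ is any flat morphism of manifolds such that $Y=g^{-1}(X)$ is reduced, then $Y\to X$ lifts to $Y'\to X'$.*

**Corollary 1.3.** *An ideal on a manifold $M$, nonzero on each component, can be canonically transformed to normal crossings by a sequence of admissible blowings-up $M'\to M$. Every flat morphism of manifolds $N\to M$ lifts to $N'\to M'$, where $N'$ is associated to the pulled-back ideal.*

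*Remarks 1.4.* (1) The natural final statement is Theorem 1.1 for all flat morphisms. We have neither a proof nor a counterexample. Our bound for the degree (§4) requires that, near the generic points of its fibres, $f$ be induced by a flat morphism of manifolds.

(2) The centres are not those given by the maximum strata of $\mathrm{inv}_X$, and they cannot be (Example 2.1). We use the algorithm of [BM1] as a subroutine. We do not treat analytic spaces, and in Corollary 1.3 we do not assert that the weak transforms of the ideal have constant order along the centres.

*The method*

The proof rests on two finiteness theorems for a fixed variety $Y$.

First, suppose that $Y$ is locally syntomic over a variety $X$. Over the generic points of $\operatorname{Sing}X$, the local degree is bounded, and only finitely many points of $Y$ occur as generic points of the fibres (Theorem 4.3). For a hypersurface $Y=V(F)$, this comes from the finite length of the module $\mathcal D[s]F^s/\mathcal D[s]F^{s+1}$.

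Secondly, the morphisms of bounded degree fall into finitely many equivalence classes (Theorem 5.1). The reason is that, by flatness, every derivation $\mathcal O_X\to\mathcal O_Y$ is an $\mathcal O_Y$-linear combination of vector fields on $X$.

We then build the desingularization by induction on codimension. A new centre is introduced only at a point to which the first theorem, or an elementary analogue of it, applies.

The induction on codimension by closures of centres is Temkin's [T1], [T2]. The equivalence in §5 is a version of Damon's $\mathcal K_V$-equivalence [Da]. Lemma 7.1 is a variant of the factorization theorem of [BV] and of the cleaning procedure of [BDMV]. The closest earlier results to Theorem 4.3 that we know concern pull-backs of singular germs by finite maps [GR], [J], and the finiteness of numerical types of maximal Cohen–Macaulay modules [DK].

## 2. Examples

*Example 2.1.* The algorithms of [BM1] and [ATW2] do not satisfy Theorem 1.1 (4). Let $X=V(uv-w^2)\subset\mathbb A^3$ and
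$$g(x,y,z)=(x-y,\ x^3+x^2y+xy^2+y^3,\ z^2).$$
Then $g$ is finite and flat, and $Y=g^{-1}(X)=V(x^4-y^4-z^4)$. Both algorithms resolve each of these two cones by blowing up its vertex.

Consider the chart $x=ex'$, $y=e$, $z=ez'$. At the point $e=z'=0$, $x'=1$ of the strict transform of $Y$, the functions $e,z'$ are coordinates. The ideal of the vertex of $X$ pulls back to $e\cdot(z'^4,ez'^2,e^2)$, which is not principal. So $g$ does not lift.

*Example 2.2.* In Corollary 1.2, "flat" cannot be replaced by "dominant", or even by "birational". Let $X=V(ab-cd)\subset\mathbb A^4$ and $g(x,y,z,w)=(x,\,y+zw,\,z,\,xw)$. Then $Y=g^{-1}(X)=V(xy)$.

A resolution that commutes with smooth morphisms must take $Y'$ to be the disjoint union of the two hyperplanes. The inverse image of the origin is a divisor in $X'$, but has codimension two in $Y'$. So there is no lift.

## 3. Basic notions

Points are points of schemes, and $\operatorname{codim}x=\dim\mathcal O_{X,x}$. For a coherent sheaf $\mathcal F$, put
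$$\nu(\mathcal F)=\operatorname{coker}(\mathcal F\otimes\mathcal F^\vee\to\mathcal End\,\mathcal F).$$
This sheaf commutes with flat pull-back, and its support is the locus where $\mathcal F$ is not locally free.

*Charts*

(3.1) Weakly syntomic morphisms are stable under composition and base change. Their fibres have no embedded points, and they are syntomic near the generic points of their fibres.

The condition is open on the source. Indeed, let $f$ be flat, and suppose that the local ring of the fibre at $u$ is a complete intersection at each of its associated primes. By prime avoidance, some function vanishing on the non-syntomic locus is a nonzerodivisor in this ring. It is then a nonzerodivisor on all nearby fibres [EGA, 11.3.8].

**Definition 3.2.** A *chart* of a variety $Y$ is an étale morphism $U\to Y$ together with a weakly syntomic morphism $f\colon U\to X$. For a chart of a pair $(Y,\mathcal J)$, we are also given a pair $(X,\mathcal I)$ with $\mathcal I\mathcal O_U=\mathcal J\mathcal O_U$.

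A *pointed chart* $(f,u)$ is a chart with a point $u\in U$ that is generic in its fibre. Its *degree* is
$$\delta(f,u)=\operatorname{length}\ \mathcal O_{U,u}/\mathfrak m_{f(u)}\mathcal O_{U,u}.$$
A set of pointed charts of $Y$ is *bounded* if the degrees are bounded and the points $u$ lie over a finite subset of $Y$.

We freely replace $U$ by an étale neighbourhood of $u$. For a pointed chart, $\operatorname{codim}u=\operatorname{codim}f(u)$. Degrees multiply under composition, and $\delta(f,u)=1$ if and only if $f$ is smooth at $u$.

(3.3) Let $Z_0\to X$ be a morphism of varieties, and let $z\in Z_0$ lie over $f(u)$. Then $Z_0\times_XU$ has a point over $z$ and $u$ which is generic in its fibre over $Z_0$. The degree at this point is at least $\delta(f,u)$, since the local ring of the new fibre is faithfully flat over that of the old one.

We say that a $Y$-variety $Z$ *descends* along the chart to $Z_0$ if $Z\times_YU\cong Z_0\times_XU$ over $U$. We use the same word for coherent sheaves on $Z$.

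*Towers and rules*

A *tower* is a finite sequence of blowings-up, whose centres are arbitrary nowhere dense closed subschemes. We disregard empty centres. The *top* of a tower is its last variety. Its *special points* are the images in the base of the associated points of its centres.

(3.4) Towers pull back by flat morphisms. If $f$ is weakly syntomic, the special points of $f^*\Theta$ are the generic points of the fibres over the special points of $\Theta$. A tower is determined by its localizations at any set of points containing its special points, provided that we keep the numbering of the centres.

A *rule* $\Phi$ assigns to each pair a tower with centres over $B(X,\mathcal I)$, and satisfies Theorem 1.1 (3). For towers, "commutes with smooth morphisms" always has this meaning. We abbreviate $\Phi(X,\mathcal I)$ to $\Phi(X)$, and write $f^*\Phi$ for its pull-back by a chart.

A rule is *bounded* if, for every pair $(Y,\mathcal J)$, the pointed charts $(f,u)$ such that $f(u)$ is special for $\Phi(X)$ form a bounded set.

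*The desingularization results that we use*

Let $(\mathcal K,d)$ be a marked ideal on a manifold with an ordered simple normal crossings boundary. A centre is admissible for $(\mathcal K,d)$ if it is transverse to the boundary and lies in the cosupport $\{\operatorname{ord}\mathcal K\ge d\}$. The transform is $(\mathcal I_{\rm exc}^{-d}\sigma^*\mathcal K,d)$. We use test sequences, equivalence and sums of marked ideals as in [BM2, §§2, 3.3]. The test sequences of a sum are those common to the summands.

**Theorem 3.5** [BM2, Theorem 1.3]. *Every marked ideal has a finite sequence of admissible blowings-up after which its cosupport is empty. The sequence commutes with smooth morphisms, and is the same for equivalent marked ideals on a given manifold.*

To *resolve* a marked ideal means to apply this sequence. Components of different dimensions are treated in order of dimension.

**Theorem 3.6** ([Be], [BM1, Chapter III], [BM2, §1.3]). *Consider the Hilbert–Samuel function $H_Z$ on the closed points of a variety $Z$.*

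*(1) $H_Z$ is upper-semicontinuous and takes finitely many values. Decreasing sequences of Hilbert–Samuel functions stabilize.*

*(2) $Z$ is normally flat along a smooth centre if and only if $H_Z$ is locally constant on it. Blowing up such a centre does not increase $H_Z$.*

*(3) Let $Z$ be embedded in a manifold, and let $a\in Z$. Étale locally at $a$, there is a marked ideal on the manifold, called a presentation, with the same test sequences as $(Z,H_{Z,a})$. In particular, the cosupports of its transforms are the loci $\{H\ge H_{Z,a}\}$ of the strict transforms of $Z$.*

## Chapter II. Finiteness of flat charts

## 4. A bound for the degree

In this section $Y$ is any variety.

**Lemma 4.1.** *Let $Y$ be closed in a manifold $N$, and let $(f,u)$ be a pointed chart. After shrinking, there are an étale morphism $V\to N$ with $V\times_NY=U$, a closed embedding of $X$ in a manifold $M$, and a flat morphism $g\colon V\to M$ which extends $f$ and satisfies $g^{-1}(X)=U$.*

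*Proof.* We may replace $u$ by a closed point of its closure at which $f$ is syntomic. Let $q$ be the dimension of the fibre at $u$. Embed $X$, near $x=f(u)$, in a manifold $M_0$ of minimal dimension $e$, so that $\mathcal I_X\subset\mathfrak m_x^2$. Étale locally, we can choose $V$ and extend $f$ to $g_0\colon V\to M_0$.

Since $f$ is syntomic, its graph is cut out in $V\times X$ by $p=\dim V-q$ equations. Let $\mathfrak c$ be the ideal of this graph in the local ring of $V\times M_0$ at $(u,x)$. The $e$ equations of the graph of $g_0$ lie in $\mathfrak c$ and are independent modulo $\mathfrak m^2$, while $\mathfrak m\mathfrak c+\mathcal I_X\subset\mathfrak m^2$. So they can be completed by $p-e$ further elements to generators of $\mathfrak c$ modulo $\mathcal I_X$.

Restrict these elements to the graph of $g_0$, obtaining $h\colon V\to\mathbb A^{p-e}$. Put $M=M_0\times\mathbb A^{p-e}$ and $g=(g_0,h)$. Then $g^{-1}(X\times0)=U$. The fibre of $g$ at $u$ has dimension $q=\dim V-\dim M$, so $g$ is flat near $u$. □

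**Lemma 4.2.** *Let $\mathcal F$ be a coherent sheaf on a $Y$-variety. The pointed charts along which $\mathcal F$ descends to a sheaf having an associated point over $f(u)$ form a bounded set.*

*Proof.* Let $x=f(u)$, and let $y\in Y$ be the image of $u$. Over $\operatorname{Spec}\mathcal O_{X,x}$, the descended sheaf has a nonzero local section killed by $\mathfrak m_x$. By flatness, the annihilator in $\mathcal O_{U,u}$ of its pull-back is $\mathfrak m_x\mathcal O_{U,u}$, which is $\mathfrak m_u$-primary.

Hence $\mathcal F$ has nonzero $\mathfrak m_y$-power torsion over $\operatorname{Spec}\mathcal O_{Y,y}$. So $y$ is the image of one of the finitely many associated points of $\mathcal F$. This torsion is killed by some $\mathfrak m_y^L$, with $L$ independent of the chart. Therefore $\mathfrak m_u^L\subset\mathfrak m_x\mathcal O_{U,u}$, which bounds the degree. □

**Theorem 4.3.** *Let $Z$ be a $Y$-variety. The pointed charts along which $Z$ descends to a variety $Z_0$, such that some generic point of $\operatorname{Sing}Z_0$ lies over $f(u)$, form a bounded set.*

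We use two facts about a nonzero function $F$ on a connected manifold, where $\mathcal D$ is the sheaf of differential operators.

(a) The module $\mathcal D[s]F^s/\mathcal D[s]F^{s+1}$ is holonomic over $\mathcal D$, and so has finite length [Ka].

(b) If $(s+1)F^s\in\mathcal D[s]F^{s+1}$, then $V(F)$ is smooth [BrM].

*Proof.* By (3.3), applied to the charts $Z\times_YU\to Z_0$ of $Z$, we may assume that $Z=Y$ and $Z_0=X$. We may also assume that $Y$ is closed in an affine manifold $N$. Let $g\colon V\to M$ be as in Lemma 4.1. Let $x=f(u)$, and let $y$ be the image of $u$.

*Step 1: $Y=V(F)$ is a hypersurface.* Put $\mathcal N=\mathcal D_N[s]F^s/\mathcal D_N[s]F^{s+1}$. Call a quotient of the $\mathcal D_{N,y}[s]$-module $\mathcal N_y$ *punctual* if the class of $F^s$ in it is killed by a power of $\mathfrak m_y$. Every element of such a quotient is then killed by a power of $\mathfrak m_y$.

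If there is a nonzero punctual quotient, then $y$ is a generic point of the support of a composition factor of $\mathcal N$. So only finitely many $y$ occur. The kernels of punctual quotients are closed under finite intersection, and by (a) there is a smallest one. Hence one power $\mathfrak m_y^L$ kills $F^s$ in all punctual quotients. It remains to construct a suitable punctual quotient from the chart.

By faithful flatness, $X=V(G)$ near $x$, and $F=w\cdot g^*G$ for a unit $w$. Let $\mathcal G$ be the ideal generated by $G$ and its first derivatives. Then $\mathcal G_x$ is $\mathfrak m_x$-primary. Let $\gamma$ be the class of $G^s$ in
$$\mathcal R=\mathcal D_M[s]G^s/\mathcal D_M[s]\,\mathcal G\,G^s .$$
Since $(s+1)(\partial_iG)G^s=\partial_iG^{s+1}$, fact (b) shows that $\gamma\ne0$ at $x$. So the annihilator $\mathfrak q$ of $\gamma$ in $\mathcal O_{M,x}$ is $\mathfrak m_x$-primary. By flatness, the annihilator of $1\otimes\gamma\in g^*\mathcal R$ in $\mathcal O_{V,u}$ is $\mathfrak q\mathcal O_{V,u}$.

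Again by flatness, $g^*(\mathcal D_M[s]G^s)$ is a $\mathcal D_V[s]$-submodule of $\mathcal O_V[1/F,s]\,(g^*G)^s$. So every operator that kills $(g^*G)^s$ kills $1\otimes\gamma$. The function $F$ also kills $1\otimes\gamma$.

Now twist the action on $g^*\mathcal R$ by the automorphism $D\mapsto w^{-s}Dw^s$ of $\mathcal D_V[s]$, which fixes $\mathcal O_V[s]$. Then $1\otimes\gamma$ is killed by $F$ and by the annihilator of $F^s$. It therefore generates, over $\mathcal D_{N,y}[s]$, a nonzero punctual quotient of $\mathcal N_y$. We conclude that $\mathfrak m_u^L\subset\mathfrak q\mathcal O_{V,u}\subset\mathfrak m_x\mathcal O_{V,u}$.

With the first reduction, this proves the theorem whenever $Z$ is a hypersurface in a manifold.

*Step 2: the general case.* The conormal sheaf $\mathcal C_Y$ of $Y$ in $N$ descends to the conormal sheaf $\mathcal C_X$ of $X$ in $M$. The latter is free at every proper generization of $x$ in $X$. If it is not free at $x$, then $x$ is an associated point of $\nu(\mathcal C_X)$, and we apply Lemma 4.2 to $\nu(\mathcal C_Y)$.

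Otherwise, $\mathcal C_Y$ is free at $y$. Cover the locus where it is locally free by finitely many open sets of $N$, on each of which $\mathcal I_Y$ has generators $F_1,\dots,F_c$ inducing a basis of $\mathcal C_Y$. Let $G_1,\dots,G_c$ be minimal generators of $\mathcal I_{X,x}$. Here $c\ge1$, since $X$ is singular at $x$. The $F_i$ and the $g^*G_i$ differ by an invertible matrix. So the hypersurface $V(\sum t_iF_i)\subset N\times\mathbb P^{c-1}$ descends along $g$ to
$$W=V\Big(\sum t_iG_i\Big)\subset M\times\mathbb P^{c-1}.$$
The singular points of $W$ are the points over $X$ at which $\sum t_i\,dG_i=0$. Such points exist over $x$, but over no proper generization of $x$. So Step 1 applies to the pointed charts $(g,u)$ of $N$, which have the same degrees as the $(f,u)$. □

## 5. Rigidity

Let $K\supset k$ be an algebraically closed field. Put $P=K[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$, and $Q=K[[y_1,\dots,y_n]]$, with maximal ideal $\mathfrak n$. Fix a finite list $J$ of ideals of $Q$. We write a list as if it were one ideal; every condition is imposed on each member.

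A *model* of $J$ is a pair $(f,I)$, where $f=(f_1,\dots,f_n)$ generates an $\mathfrak n$-primary ideal $\mathfrak a$, and $I$ is a list of ideals of $P$ with $I(f)Q=J$. Its *degree* is $\dim_KQ/\mathfrak a$.

Through $f$, the ring $Q$ is a free $P$-module. Choose a basis $b_0=1,b_1,b_2,\dots$, with $b_j\in\mathfrak n$ for $j\ge1$. Then
$$J+\mathfrak a^s=\bigoplus_j b_j\,(I+\mathfrak m^s).\tag{5.0}$$

Two models $(f,I)$ and $(f',I')$ are *equivalent* if some $K[[y]]$-automorphism of $K[[x,y]]$ carries $IK[[x,y]]$ to $I'K[[x,y]]$, and the graph ideal $(x-f)$ to $(x-f')$.

**Theorem 5.1.** *For every $\delta$, the models of $J$ of degree at most $\delta$ fall into finitely many equivalence classes.*

Let $\operatorname{Der}(I)$ denote the module of vector fields on $P$ that preserve $I$. We use two ways of producing equivalent models.

- A *change of coordinates* $\varphi$ replaces $(f,I)$ by $(\varphi\circ f,\ I\circ\varphi^{-1})$.
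- A *flow* is given by $\eta=\sum_{j\ge1}b_j(y)\theta_j$, where $\theta_j\in\operatorname{Der}(I)$. The series $\exp\eta$ converges $y$-adically to an automorphism of $K[[x,y]]$ that preserves $I$. It replaces $(f,I)$ by $(f',I)$, where $f'=((\exp\eta)x)|_{x=f}$, provided that $(f')$ is $\mathfrak n$-primary.

**Lemma 5.2.** *There is an integer $c\ge0$, depending only on $J$, with the following property. If $(f,I)$ is a model, $s\ge c$, and $v$ is a vector field on $P$ with $v(I)\subset I+\mathfrak m^s$, then $v$ is congruent modulo $\mathfrak m^{s-c}$ to an element of $\operatorname{Der}(I)$.*

*Proof.* We use Huneke's uniform Artin–Rees theorem [Hu, Theorem 4.12]. For finite modules $L'\subset L$ over a Noetherian local ring, it gives $c$ such that $\mathfrak b^sL\cap L'\subset\mathfrak b^{s-c}L'$ for all ideals $\mathfrak b$ and all $s\ge c$. Apply it to the image of the map
$$\operatorname{Der}Q\to(Q/J)^r,\qquad w\mapsto(wF_1,\dots,wF_r),$$
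where the $F_i$ generate $J$. The kernel of this map is $\operatorname{Der}(J)$.

Let $\Delta$ be the Jacobian determinant of $f$. In characteristic zero, $\Delta\notin\mathfrak a$ [SS]. So there is a $P$-linear map $\tau\colon Q\to P$ with $\tau(\Delta)=1$.

By Cramer's rule, there is a vector field $\tilde v$ on $Q$ with $\tilde v(h(f))=\Delta\cdot(vh)(f)$ for all $h\in P$. Then $\tilde v(J)\subset J+\mathfrak a^s$. Hence $\tilde v\equiv w$ modulo $\mathfrak a^{s-c}$, for some $w\in\operatorname{Der}(J)$.

Put $\theta(h)=\tau(w(h(f)))$. This is a vector field on $P$. It preserves $I$ because $\tau(J)\subset I$, and $v-\theta$ takes values in $\tau(\mathfrak a^{s-c})\subset\mathfrak m^{s-c}$. □

**Lemma 5.3.** *If $(f,I)$ and $(f',I')$ are models and $f'\equiv f$ modulo $\mathfrak a^{c+2}$, then they are equivalent.*

*Proof.* Suppose that $f'\equiv f$ modulo $\mathfrak a^s$, where $s\ge c+2$. Then $(f')=\mathfrak a$. Write $f'-f=\sum_jb_jv_j(f)$, where the $v_j$ are vector fields on $P$ with coefficients in $\mathfrak m^s$. For $h'\in I'$, Taylor's formula gives
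$$h'(f)+\sum_jb_j\,(v_jh')(f)\in J+\mathfrak a^{2s}.$$
By (5.0), $I'\subset I+\mathfrak m^s$, and $v_j(I')\subset I+\mathfrak m^{2s}$ for $j\ge1$. By symmetry, $I\subset I'+\mathfrak m^s$. Therefore $v_j(I)\subset I+\mathfrak m^{2s-1}$ for $j\ge1$.

Since $2s-1-c\ge s+1$, Lemma 5.2 gives $\theta_j\in\operatorname{Der}(I)$ congruent to $v_j$ modulo $\mathfrak m^{s+1}$. Apply the flow of $\sum_{j\ge1}b_j\theta_j$ to $(f,I)$, and the change of coordinates $x-v_0(x)$ to $(f',I')$. The new maps agree modulo $\mathfrak a^{s+1}$.

Both automorphisms are the identity modulo $(x)^s$. So we can repeat the process, and the two sequences of composite automorphisms converge. The limits carry the two graph ideals to the same ideal. They carry $I$ and $I'$ to ideals which agree modulo $(x)^s$ for every $s$, and which are therefore equal. □

*Proof of Theorem 5.1.* For models of degree at most $\delta$, we have $\mathfrak n^\delta\subset\mathfrak a$. By Lemma 5.3, the class of such a model is determined by the $\ell$-jet of $f$, where $\ell=\delta(c+2)$.

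Let $\Sigma$ be a nonempty union of classes of such models. Let $Z$ be the Zariski closure of the set of their $\ell$-jets. We show that the jets of a single class contain a nonempty open subset of $Z$. Removing this class makes $Z$ strictly smaller, so the theorem follows by Noetherian induction.

Fix generators $F=(F_1,\dots,F_r)$ of $J$. For each model in $\Sigma$, choose $r$ generators $G$ of $I$, and a matrix $A$ over $Q$ with $G(f)=AF$. Put $\ell'=\delta(\ell+1+c)$. Let $\widetilde Z$ be the Zariski closure of the $\ell'$-jets of the triples $(f,G,A)$. The equation $G(f)\equiv AF$ modulo $\mathfrak n^{\ell'+1}$ holds on $\widetilde Z$.

The projection $\widetilde Z\to Z$ has dense image. By generic smoothness, we can choose one of our triples so that $Z$ is smooth at the $\ell$-jet of $f$, of dimension $d$ say, and the projection is surjective on tangent spaces there.

A tangent vector $(\varepsilon,\dot G,\dot A)$ to $\widetilde Z$ at this triple satisfies
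$$\dot G(f)+DG(f)\,\varepsilon\equiv0\pmod{J+\mathfrak a^{\ell+1+c}}.$$
Write $\varepsilon=\sum b_jv_j(f)$. By (5.0) and Lemma 5.2,
$$\varepsilon\equiv v_0(f)+\sum_{j\ge1}b_j\theta_j(f)\pmod{\mathfrak n^{\ell+1}},$$
where $\theta_j\in\operatorname{Der}(I)$. Moreover $v_0(0)=0$, because $\varepsilon(0)=0$.

Choose $d$ such vectors that project to a basis of the tangent space of $Z$. Let $v_0^i$ and $\eta_i=\sum_jb_j\theta_j^i$ be the corresponding vector fields. For $t\in K^d$, apply to $f$ the flow of $\sum t_i\eta_i$, and then the map $x+\sum t_iv_0^i$. Call the result $f_t$.

Every jet of $f_t$ is polynomial in $t$. The condition that the degree be at most $\delta$ is open on $\delta$-jets. So, for $t$ in a Zariski neighbourhood of $0$, we obtain models in the class of $(f,I)$. Their $\ell$-jets define a morphism to $Z$ whose differential at $0$ is an isomorphism. Its image contains a nonempty open subset of $Z$. □

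## 6. Finitely many charts suffice

Let $\Phi$ be a rule, and let $a$ be a geometric point of a pair $(Y,\mathcal J)$. Let $\mathcal T_\Phi(Y,a)$ denote the set of towers over the strict henselization of $Y$ at $a$ which have the form $f^*\Phi$, for a chart $f$ defined on an étale neighbourhood of $a$.

**Lemma 6.1.** *Let $Y$ be closed in a manifold $N$, and let $a\in Y(K)$. For $i=1,2$, let $f_i$ be a chart at $a$ with target $(X_i,\mathcal I_i)$. Suppose that the completions of the $(X_i\times N)_K$ at the points $(f_i(a),a)$ are isomorphic over $N_K$, by an isomorphism that matches the ideals $\mathcal I_i$ and the graphs of the $f_i$. Then $f_1^*\Phi=f_2^*\Phi$ in $\mathcal T_\Phi(Y,a)$.*

*Proof.* Artin's approximation theorem says that a formal solution of polynomial equations can be approximated, to any order, by a solution on an étale neighbourhood [Ar, §2]. Equalities of ideals are expressed by such equations. So the $(X_i\times N)_K$ have a common étale neighbourhood over $N_K$, on which the ideals agree and the graphs agree.

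This neighbourhood is defined over a smooth finitely generated $k$-subalgebra of $K$. Its projections to $X_1$ and $X_2$ therefore factor through smooth morphisms from a single $k$-variety, on which $\mathcal I_1$ and $\mathcal I_2$ agree. Hence $\Phi(X_1)$ and $\Phi(X_2)$ have the same pull-back to the neighbourhood.

Restrict to the graph. The towers $f_i^*\Phi$ then agree over the henselization of $Y_K$ at $a$, which is faithfully flat over the strict henselization of $Y$. □

**Lemma 6.2.** *If $p\colon Y_1\to Y$ is smooth, then pull-back is a bijection $\mathcal T_\Phi(Y,p(a))\to\mathcal T_\Phi(Y_1,a)$.*

*Proof.* Injectivity follows from faithful flatness. For surjectivity, we may take $Y_1=Y\times\mathbb A^1$, with coordinate $t$. It suffices to show that the tower of a chart $f\colon U\to X$ of $Y_1$ comes from a chart of $Y$, near each closed point $u\in U$. A finite extension of $k$ is an étale base change. So we may assume that $u$ is rational and $t(u)=0$. Put $x=f(u)$.

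Among the charts with the same tower near $u$, choose $f$ so that $\dim_xX$ is least. Then every derivation of $\mathcal O_{X,x}$ that preserves $\mathcal I$ also preserves $\mathfrak m_x$. Otherwise, its formal flow would express $(X,\mathcal I)$ as a product with a line. By Artin approximation, the same would hold étale locally, and we could project along that line.

The derivation $\partial_t\circ f^*\colon\mathcal O_X\to\mathcal O_U$ maps $\mathcal I$ into $\mathcal I\mathcal O_U$. By flatness, it equals $\sum c_j\,f^*\circ\theta_j$, where $c_j\in\mathcal O_{U,u}$ and the $\theta_j$ are derivations of $\mathcal O_{X,x}$ preserving $\mathcal I$. In particular, $\partial_t$ preserves the ideal of the fibre through $u$. So the completed local ring of this fibre has the form $R[[t]]$.

Let $f_0$ be the restriction of $f$ to $\{t=0\}$, which is étale over $Y$. Since $t$ is a nonzerodivisor on the fibre, $f_0$ is flat at $u$. Its completed fibre is $R$. Like $R[[t]]$, this ring is a complete intersection at its associated primes. By (3.1), $f_0$ is a chart of $Y$ near $u$.

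Embed $Y$ locally in a manifold $N$, and lift the $c_j$ to the completion of $N\times\mathbb A^1$. On the completion of $X\times N\times\mathbb A^1$, the derivation $\partial_t+\sum c_j\theta_j$ preserves $\mathcal I$ and the ideal of the graph of $f$. Integrating it from $t=0$, we get an automorphism over $N\times\mathbb A^1$ which preserves $\mathcal I$ and carries the graph of $f$ to the graph of $f_0\circ p$. Now apply Lemma 6.1. □

**Proposition 6.3.** *Let $\Phi$ be a bounded rule and $(Y,\mathcal J)$ a pair. Then each $\mathcal T_\Phi(Y,a)$ is finite. Moreover, there are finitely many charts $f_i\colon U_i\to X_i$ such that, for every chart $f\colon U\to X$, the tower $f^*\Phi$ is étale locally the pull-back of some $f_i^*\Phi$ by a $Y$-morphism $U\to U_i$.*

*Proof.* By boundedness and (3.4), the special points of all the towers $f^*\Phi$ lie over one finite set $\Xi\subset Y$. We prove finiteness by induction on the codimension of the image $y$ of $a$.

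Consider first the towers for which the closed point is not special. The strict henselization has only finitely many points over $\Xi$. By induction, there are finitely many possible localizations at each non-closed one. These can be numbered in finitely many ways, since every nonempty centre appears in one of them. So there are finitely many such towers, by (3.4).

The remaining towers come from pointed charts $(f,u)$ over $y$ of bounded degree. Embed $Y$ locally in a manifold $N$, and extend $f$ to $g\colon V\to M$ by Lemma 4.1. Choose functions $z_1,\dots,z_q$ on $V$ that induce a transcendence basis of the residue field of $u$ over that of $f(u)$. Replace $g$ by $(g,z)$, and $X$ by $X\times\mathbb A^q$. This changes neither the tower nor the degree, and $g$ becomes quasi-finite and flat at $u$.

Now regard $a$ as a point of $N(K)$, and complete $N_K$ at $a$. We obtain a model, of bounded degree, of the fixed list consisting of the ideals of $Y$ and $V(\mathcal J)$. Theorem 5.1 and Lemma 6.1 give finiteness.

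The number of points over $\Xi$ in a strict henselization of $Y$ is bounded, because the closures of the points of $\Xi$ have finite normalizations. So the lengths of the towers in all the sets $\mathcal T_\Phi(Y,a)$ are bounded by one integer $r$.

Let $\mathcal S$ be the étale sheaf of sets on $Y$ whose sections are the sequences of exactly $r$ blowings-up (empty centres allowed) that are locally of the form $f^*\Phi$. Its stalks are finite. By (3.4), it injects into $\prod_{\xi\in\Xi}\iota_{\xi*}\iota_\xi^*\mathcal S$, where $\iota_\xi$ is the inclusion of the point $\xi$.

Each factor embeds in the direct image of a finite constant sheaf by a finite morphism, namely the normalization of $\overline{\{\xi\}}$ in a finite field extension. Hence $\mathcal S$ is constructible, and is generated by finitely many sections over étale $Y$-varieties [SGA4, IX, 2.7, 2.9, 2.14]. Cover each of these varieties by finitely many charts on which the section has the form $f_i^*\Phi$. □

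## Chapter III. Desingularization

## 7. Making a centre admissible

We need to make the closure of a centre admissible, without modifying the open set on which it is already admissible. In this section we keep the same letters for objects and their transforms.

**Lemma 7.1.** *Let $C$ be a manifold with a simple normal crossings boundary $F$, and let $T\supset F$ be closed and nowhere dense. Let $\mathcal H$ be an ideal, locally generated by $s\ge1$ elements, such that $V(\mathcal H)\setminus T$ is smooth of pure codimension $s$. Let $S$ be the closure of $V(\mathcal H)\setminus T$.*

*Then there is a sequence of blowings-up over $T$, admissible for $(\mathcal H,1)$, after which $\mathcal H=\mathcal I_S$ and $S$ is transverse to $F$. The sequence depends only on $(C,F,\mathcal H,S)$, and commutes with smooth morphisms.*

*Proof.* If $\mathcal H\subset\mathcal K$, then every sequence admissible for $(\mathcal K,1)$ is admissible for $(\mathcal H,1)$.

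(a) Start to resolve $(\mathcal I_S,1)$. By functoriality, outside $\operatorname{Sing}S\cup F$ the resolution is the single blowing-up of $S$. Stop just before this step. The earlier centres lie over $T$. Now $S$ is a union of components of an admissible centre, so it is transverse to $F$.

(b) The map $\mathcal H|_S\to\mathcal I_S/\mathcal I_S^2$ is locally given by an $s\times s$ matrix, which is invertible outside $T$. Let $\mathcal M_i\subset\mathcal O_S$ be the ideal of its $i\times i$ minors. Resolve $(\mathcal M_1\cdots\mathcal M_s,1)$ on $S$, and blow up the same centres in $C$.

To see the effect, write $C$ étale locally as $S\times\mathbb A^s$, compatibly with $F$. Then $\mathcal H$ is generated by elements $\sum_ja_{ij}x_j+q_i$, where $a_{ij}\in\mathcal O_S$ and $q_i\in(x)^2$. Near the strict transform of $S$, the blowings-up replace $x$ by $ex$ and divide $\mathcal H$ by $e$. Here $e$ is the monomial that generates the total transform of $\mathcal M_1\cdots\mathcal M_s$. So the new $q_i$ lie in $e\cdot(x)^2$.

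All the $\mathcal M_i$ are now invertible. The matrix $(a_{ij})$ can therefore be diagonalized locally, with monomial entries $m_1\mid m_2\mid\cdots\mid m_s$ that divide $e$. After a change of the coordinates $x$,
$$\mathcal H=(m_1x_1,\dots,m_sx_s)\quad\text{near each point of }S,\tag{7.0}$$
where the $x_j$ and the equations of $F$ form part of a coordinate system.

(c) For $i=1,\dots,s$ in turn, define $\mathcal K_i$ as follows. Form the matrix of derivatives of generators of $\mathcal H$, logarithmic with respect to $F$, and add its $i\times i$ minors to $\mathcal H$. The cosupport of $\mathcal K_i$ lies over $T$. Resolve $(\mathcal K_i,1)$.

Suppose inductively that $m_1=\dots=m_{i-1}=1$ in (7.0). Then $\mathcal K_i=(x_1,\dots,x_{i-1},m_i)$ near $S$. Its resolution does not involve $x_i,\dots,x_s$. The centres lie in the strict transforms of $V(x_1,\dots,x_{i-1})$, and along the last of these the total effect is division by $m_i$. So $S$ remains transverse to $F$, and (7.0) holds again with $m_j/m_i$ in place of $m_j$, for $j\ge i$.

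(d) Now $\mathcal H=\mathcal I_S$ near $S$. So $\mathcal H=\mathcal I_S\mathcal K$, where $V(\mathcal K)$ lies over $T$ and is disjoint from $S$. Resolve $(\mathcal K,1)$. □

**Proposition 7.2.** *Let $X$ be a reduced variety with boundary $E$, and let $T\subset X$ be closed and nowhere dense. Let $C$ be the closure of an admissible subscheme of $X\setminus T$; we allow $C=X$.*

*Then there is a sequence of admissible blowings-up over $T$ after which the strict transform of $C$ is admissible. The sequence commutes with smooth morphisms.*

*Proof. Step 1: smoothness and normal flatness.* Call a closed point of $C$ *deficient* if, at that point, $C$ is singular or $X$ is not normally flat along $C$. The deficient points form a closed subset of $T$.

Let $h$ be the lexicographically largest value of $(H_C,H_X)$ at a deficient point. Let $W$ be the set of deficient points with this value. The value at a deficient point differs from the values at nearby non-deficient points. So $W$ is closed, and near $W$ it is the whole locus of the value $h$.

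Near a point of $W$, embed $X$ in a manifold $M$ of minimal dimension. The embedding remains minimal at nearby points of $W$. Any two such embeddings are therefore étale locally isomorphic along $W$. Let $\mathcal P$ be the sum of presentations of $H_C$ and $H_X$ on $M$. Give $M$ the empty boundary, to which later exceptional divisors will be added.

Run through the subsets $A$ of the present list $E$, by decreasing cardinality and then lexicographically, ending with $A=\emptyset$. For each $A$, resolve $\mathcal P+(\mathcal I_{E_A},1)$. Here $E_A\subset X\subset M$ is the current intersection of the members of $A$.

After this step, $E_A$ is disjoint from the cosupport of $\mathcal P$. So the centres used for $A$ lie in the members of $A$ and miss the other old members. They are transverse to the new divisors, and $H_X$ is constant on them. Hence they are admissible.

The equivalence classes of these marked ideals do not depend on the choice of presentations. By Theorem 3.5, the local sequences glue, and they commute with smooth morphisms. (The gluing is the same as in [BM2, §§1.3, 7].)

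At the end, the value $h$ has been replaced over $W$ by finitely many values that are smaller in the product order. By Theorem 3.6 (1) and König's lemma, finitely many repetitions remove all deficient points.

From now on, the centres are smooth and nowhere dense in $C$. By Theorem 3.6, $X$ is normally flat along such centres. It also remains normally flat along $C$, because $H_X$ can neither increase nor fall below its generic value on $C$.

*Step 2: transversality.* We work on the manifold $C$. Call the present members of $E$ *old*, and ignore a member on any component of $C$ that it contains. Let $F$ consist of the divisors created during this step. Run through the nonempty sets $A$ of old members, in the same order as before. For each $A$, apply Lemma 7.1 to the ideal $\mathcal H_A$ generated by the equations of the members of $A$.

We claim that the centres are transverse to $E$, and that the conclusion of the lemma persists for the sets already treated. The centres used for $A$ lie in all members of $A$ and are transverse to $F$. So we need only consider points of $V(\mathcal H_A)$ that lie on further old members.

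Such a point lies on a set $V(\mathcal H_{A'})$ that has already been treated, where $A'\supsetneq A$ consists of all the old members through the point. There the whole boundary has simple normal crossings on $C$, and $S=V(\mathcal H_A)$. The data of Lemma 7.1 do not involve the coordinates defining the members of $A'\setminus A$. By functoriality, neither do the centres. So the centres are transverse to $E$, and the boundary keeps simple normal crossings over the point. This proves the claim.

At the end, each $V(\mathcal H_A)$ is smooth of codimension $|A|$, is transverse to $F$, and has no component in $F$. So $C$ is transverse to $E$. □

## 8. Proof of the main theorem

A tower is *good* over a point $x$ if it satisfies Theorem 1.1 (1) and (2) over $\operatorname{Spec}\mathcal O_{X,x}$. A tower $\Theta$ *dominates* $\Theta'$ over $x$ if the top of $\Theta$ maps to the top of $\Theta'$ over $\operatorname{Spec}\mathcal O_{X,x}$. Both conditions are open.

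We construct rules $\Phi_0,\Phi_1,\dots$ with the following properties.

(8.1) (1) $\Phi_c$ is bounded, and its special points have codimension at most $c$.

(2) $\Phi_c$ is good over all points of codimension at most $c$.

(3) For every chart $f\colon U\to X$ of a pair $(Y,\mathcal J)$, the tower $\Phi_c(U)$ dominates $f^*\Phi_c$ over all points of codimension at most $c$.

The empty tower serves as $\Phi_0$.

Fix $c\ge1$, and let $\Psi$ be a rule. Call a point $x\in X$ of codimension $c$ *bad* for $\Psi$ if $\Psi(X)$ is not good over $x$. Call it *active* for $\Psi$ if there are a chart $g\colon V\to X''$ of $(X,\mathcal I)$ and a point $v\in V$ over $x$, such that $\Psi(V)$ does not dominate $g^*\Psi$ over $v$.

**Lemma 8.2.** *Let $\Psi$ be a bounded rule which satisfies (8.1) (2) and (3) in codimension less than $c$. For every pair $(Y,\mathcal J)$, the pointed charts $(f,u)$ such that $f(u)$ is bad or active form a bounded set. In particular, a pair has only finitely many bad or active points.*

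*Proof.* Put $x=f(u)$.

*Bad points.* By Proposition 6.3, we may replace $Y$ by one of finitely many étale $Y$-varieties, and assume that $f^*\Psi$ comes from a fixed tower $\Theta$ over $Y$.

Let $X_j$, $C_j$, $E_j$ be the varieties, centres and boundaries of $\Psi(X)$, and put $C_r=X_r$. Consider the following objects:

- the schemes $C_j\cap E_A$, for all subsets $A\subset E_j$, including $A=\emptyset$;
- the scheme $V(\mathcal I\mathcal O_{X_r})$;
- the sheaves $\nu(\mathcal I_{C_j}^m/\mathcal I_{C_j}^{m+1})$ on $C_j$.

They commute with flat base change. So the corresponding objects formed from $\Theta$ descend to them. The locus where a centre of $\Theta$ fails normal flatness is closed. Hence finitely many values of $m$, depending only on $\Theta$, suffice to detect this failure, both for $\Theta$ and for $\Psi(X)$ over $x$.

Work over $\operatorname{Spec}\mathcal O_{X,x}$, and consider the first condition of goodness that fails. It fails only over $x$. There are four cases.

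(i) Some $C_j\cap E_A$ is singular. Then a generic point of its singular locus lies over $x$.

(ii) All the $C_j\cap E_A$ are smooth, but $C_j$ is not transverse to $E_j$ at a point $z$. Let $A$ consist of the members through $z$ that do not contain $C_j$ near $z$. The component of $C_j\cap E_A$ through $z$ has codimension less than $|A|$ in $C_j$. Transversality fails along this whole component, so its generic point lies over $x$.

(iii) Normal flatness fails. Then one of the sheaves $\nu$ has an associated point over $x$.

(iv) $\mathcal I\mathcal O_{X_r}$ is not the ideal of a divisor supported in $E_r$. Then $V(\mathcal I\mathcal O_{X_r})$ has an associated point over $x$.

Apply Theorem 4.3 in case (i), and Lemma 4.2 in the other cases.

*Active points.* Given two towers $\Theta$ and $\Theta'$, let $Z_0$ be the top of $\Theta$. Let $\mathcal K_j$ be the inverse image on $Z_j$ of the ideal of the $j$-th centre of $\Theta'$, and let $Z_{j+1}$ be the blowing-up of $\mathcal K_j$. Then $\Theta$ dominates $\Theta'$ over a point if and only if all the sheaves $\bigwedge^2\mathcal K_j$ vanish over it. This construction commutes with flat base change.

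Let $(g,v)$ witness that $x$ is active. Replace $X$ by $V$, and $U$ by $U\times_XV$. Then $f$ and $g\circ f$ are both charts of $Y$. By Proposition 6.3, we may replace $Y$ by one of the finitely many $U_i\times_YU_j$, and assume that $f^*\Psi$ and $(g\circ f)^*\Psi$ come from fixed towers $\Theta$ and $\Theta'$.

The sheaves $\bigwedge^2\mathcal K_j$ descend along $f$. One of the descended sheaves is nonzero over $v$, and all of them vanish over its proper generizations. So one of them has an associated point over $v$, and Lemma 4.2 applies.

The last assertion follows by taking $f$ to be the identity. □

(8.3) *Extension by closure.* Suppose that to each pair we attach a tower, with centres over $B(X,\mathcal I)$, over an open set $X^\circ$ that contains all points of codimension at most $c$. Suppose that this tower is well defined up to shrinking $X^\circ$, and commutes with smooth morphisms.

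Shrink $X^\circ$ until all special points have codimension at most $c$. Then extend the tower to $X$ by taking the schematic closures of the successive centres. This introduces no new special points. Schematic closure commutes with flat base change, so we obtain a rule.

*Proof of Theorem 1.1.* Suppose that $\Phi_{c-1}$ has been constructed.

*Step 1: removing the bad points.* Let $T$ be the closure of the set of bad points of $\Phi_{c-1}(X)$. Then $T\subset B(X,\mathcal I)$. Choose $X^\circ$ so that the tower is good over $X^\circ\setminus T$.

We run through the tower again over $X^\circ$. Before each blowing-up, apply Proposition 7.2 to the closure of the part of its centre that lies outside $T$. Then blow up the resulting admissible centre. At the end, apply Proposition 7.2 to the whole variety.

The pull-back of $\mathcal I$ is now the product of a largest possible monomial in the components of the boundary and an ideal $\mathcal K$ with cosupport over $T$. Resolve $(\mathcal K,1)$, and extend by closure.

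We obtain a rule $\Psi_1$ which is good in codimension at most $c$, and agrees with $\Phi_{c-1}$ in codimension less than $c$. Its new special points are bad points of $\Phi_{c-1}$. So it is bounded, by Lemma 8.2.

*Step 2: passing from $\Psi_i$ to $\Psi_{i+1}$.* Suppose that $\Psi_i$ is a bounded rule with special points of codimension at most $c$, which is good in codimension at most $c$ and agrees with $\Phi_{c-1}$ in codimension less than $c$. We continue the tower $\Psi_i(X)$ over its finitely many active points, working over an open set $X^\circ$ on which it is good.

Let $x$ be active, and let $\bar x$ be a geometric point over $x$. The set $\mathcal T=\mathcal T_{\Psi_i}(X,\bar x)$ is finite. Let $Z$ be the current top, pulled back to the strict henselization at $\bar x$. It is regular.

Suppose that $Z$ already factors through the first $j$ blowings-up of each $\Theta\in\mathcal T$. For each $\Theta$, pull back to $Z$ the ideal of the next centre (the unit ideal if there is none), and divide by its divisorial part. The quotient $\mathcal K_\Theta$ has cosupport over the closed point, because domination holds in codimension less than $c$.

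The product $\prod_{\Theta\in\mathcal T}\mathcal K_\Theta$ is Galois invariant and contains a power of $\mathfrak m_x$. So it descends to the top over $\operatorname{Spec}\mathcal O_{X,x}$. After shrinking $X^\circ$, these products, for all the active points, define one ideal $\mathcal K$ with cosupport over the closure of the active points.

Resolve $(\mathcal K,1)$. The tower remains good, and every $\mathcal K_\Theta$ becomes invertible. So the new top factors through the first $j+1$ blowings-up of each $\Theta$.

After finitely many such steps, extend by closure. The construction commutes with smooth morphisms, by Lemma 6.2. So we obtain a rule $\Psi_{i+1}$. Its new special points are active for $\Psi_i$, so it is bounded, by Lemma 8.2. It has the other properties assumed of $\Psi_i$, and also the following two.

(8.4) Over points of codimension at most $c$:

(1) $\Psi_{i+1}$ dominates $g^*\Psi_i$, for every chart $g$;

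(2) $\Psi_{i+1}=\Psi_i$, except over the points that are active for $\Psi_i$.

*Step 3: termination.* Suppose that $x$ is active for $\Psi_i$, where $i\ge2$, and let $(g,v)$ be a witness. By (8.4) (1), $\Psi_i$ and $\Psi_{i-1}$ differ over $g(v)$. By (8.4) (2), $g(v)$ is active for $\Psi_{i-1}$. In particular, $g(v)$ has codimension $c$, so $(g,v)$ is a pointed chart.

Its degree is at least $2$. Otherwise $g$ would be smooth at $v$, and $g^*\Psi_i$ would equal $\Psi_i(V)$ near $v$.

Composing such charts, we find a pointed chart over $x$, of degree at least $2^{i-1}$, whose image point is active for $\Psi_1$. By Lemma 8.2 for $\Psi_1$, these degrees are bounded in terms of $(X,\mathcal I)$. So $X$ has no active points for large $i$, and the towers $\Psi_i(X)$ stabilize. Let $\Phi_c(X)$ be the stable tower.

Then $\Phi_c$ is a rule that satisfies (8.1) (2) and (3). Each of its special points is either special for $\Psi_1$ or active for some $\Psi_i$. A pointed chart of $Y$ whose image point is of the second kind can be composed with one of the charts just constructed. This does not decrease the degree, and the new image point is active for $\Psi_1$. So $\Phi_c$ is bounded, again by Lemma 8.2. This completes the induction.

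For $c\ge\dim X$, the tower $\Phi_c(X)$ does not depend on $c$. We associate this tower to $(X,\mathcal I)$. Assertions (1), (2) and (3) of the theorem hold by construction.

If $f\colon Y\to X$ is as in (4), then $f$ is a chart of $(Y,\mathcal I\mathcal O_Y)$. By (8.1) (3), with $c$ large, it lifts over every point of $Y$. The lift is unique, and hence global, because $Y'$ is reduced and $f^{-1}(B(X,\mathcal I))$ is nowhere dense. □
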